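\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{thmM}{Theorem \ref{MainThm}}
\newtheorem*{thmR}{Theorem \ref{thm:resolution}}

\begin{document}
\title{Duality and Finite Resolutions for $K(n)$-local Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

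\begin{abstract}
Behrens built a spectrum $Q(\ell)$ from topological modular forms and isogenies of degree $\ell$, and conjectured that the $K(2)$-local sphere is an extension of $Q(\ell)$ by its Spanier--Whitehead dual. We prove this at every odd prime, and at the prime $2$ after composing one of the maps with a Galois involution. We work with modules over the spherical Iwasawa algebra of a compact $p$-adic Lie group, where the Segal conjecture allows us to attach equivariant cells. The same method shows that at every height $n$ and every prime, the $K(n)$-local sphere has a resolution of length $n^2$ by summands of products of higher real $K$-theories.
\end{abstract}

\maketitle

\section{Introduction}

Stojanoska \cite{Sto} showed that the Anderson dual of $Tmf[1/2]$ is $\Sigma^{21}Tmf[1/2]$. She proved Serre duality on a cover of the moduli stack of elliptic curves and descended it using the vanishing of a Tate spectrum. Her last corollary recovers the Gross--Hopkins dual of $L_{K(2)}Tmf$, which Behrens \cite{Beh06} had needed in order to describe the $K(2)$-local sphere $S_{K(2)}$ by modular forms.

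For a prime $\ell\neq p$, Behrens defined $Q(\ell)$ as the totalization of a $K(2)$-localized semicosimplicial ring spectrum with terms
\begin{equation}\label{eq:Q}
TMF,\qquad TMF\times TMF_0(\ell),\qquad TMF_0(\ell),
\end{equation}
whose coface maps come from isogenies. He conjectured that for suitable $\ell$ this is one half of the sphere, the other half being the $K(2)$-local Spanier--Whitehead dual $DQ(\ell)$. At $p=2$ the sphere is to be replaced by a quadratic Galois extension $\tilde S$, which is self-dual by its trace form; see \cite{Beh06,Beh07,BL,BO}. He proved the case $p=3$, $\ell=2$ by comparison with the resolution of Goerss--Henn--Mahowald--Rezk \cite{GHMR}. We know of no earlier proof of the general statement.

Our main result is the following. In it, $\eta$ denotes the unit of $Q(\ell)$.

\begin{thmM}
If $p$ is odd and $\ell$ generates $\Z_p^\times$ topologically, there is a cofiber sequence
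\[ DQ(\ell)\xrightarrow{D\eta}S_{K(2)}\xrightarrow{\eta}Q(\ell).\]
If $p=2$ and $\ell\equiv\pm3 \pmod 8$, and $\sigma$ is the Galois involution of $\tilde S$, there is a cofiber sequence
\[ DQ(\ell)\xrightarrow{\sigma\circ D\eta}\tilde S\xrightarrow{\eta}Q(\ell).\]
\end{thmM}

The resolution of \cite{GHMR} is also an instance of a broader expectation, recalled for example in \cite{BBS}. Let $E_n$ be a Lubin--Tate spectrum of height $n$ and $\G_n$ its extended stabilizer group. One expects $S_{K(n)}$ to be built in finitely many steps from the higher real $K$-theories $E_n^{hF}$, for $F\le\G_n$ finite. Henn \cite{Henn} constructed such resolutions when $p-1\nmid n$ and when $n=p-1$, and the case $n=p=2$ is treated in \cite{Bea,BG,Henn2}. Symonds \cite{Sym} developed the algebraic theory of permutation resolutions for profinite groups. We obtain topological resolutions in all cases, with length equal to the dimension of the group.

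\begin{thmR}
Let $n\geq1$, let $p$ be any prime, and let $H\le\G_n$ be a closed subgroup of dimension $d$. There is a tower
\[E_n^{hH}=\mathcal X_d\to\mathcal X_{d-1}\to\cdots\to\mathcal X_0\to\mathcal X_{-1}=0\]
in which the fiber of $\mathcal X_i\to \mathcal X_{i-1}$ is $\Sigma^{-i}\mathcal Z_i$, and $\mathcal Z_i$ is a retract of a finite product of spectra $E_n^{hF}$ with $F\le H$ a finite $p$-group. The sequence $E_n^{hH}\to\mathcal Z_0\to\cdots\to\mathcal Z_d$ induces a resolution on Morava modules. In particular, $S_{K(n)}$ has such a resolution of length $n^2$.
\end{thmR}

The picture behind the main theorem is as follows. Modulo its center, $\G_2$ resembles the fundamental group of a closed $3$-orbifold. The isogenies give a graph in this orbifold, and we show that it behaves like the spine of a Heegaard splitting whose two sides are isomorphic. As in \cite{Sto}, duality is easy on a torsion-free cover and the work lies in the finite subgroups. We treat them one at a time, using the Segal conjecture and the arithmetic of quaternion orders. The dualizing sphere that we use is that of \cite{Str,BGHS}, and the use of Poincar\'e duality to complete half of a resolution goes back to \cite{GHMR,Henn}.

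We do not know whether $\sigma$ can be omitted at $p=2$, and we do not identify the spectra $\mathcal Z_i$ explicitly.

\section{Dualities}\label{sec:dualities}

We start with the module categories in which the argument takes place. Let $\Sp$ be the $p$-complete sphere, and write $\otimes$ for the tensor product over $\Sp$. Group actions are Borel unless we say otherwise. For a countable inverse limit of finite sets $Z=\lim Z_i$, put $\Sp[[Z]]=\lim\Sp[Z_i]$. This is flat over $\Sp$, with $\pi_0=\Z_p[[Z]]$.

Let $G$ be a compact $p$-adic Lie group of dimension $d$, and fix an open normal torsion-free pro-$p$ subgroup $U$. We use the following facts \cite{Laz,Serre65,DDMS}. The ring $\Z_p[[G]]$ is Noetherian and semilocal, $\Z_p[[U]]$ has finite global dimension, and $U$ is a Poincar\'e duality group of dimension $d$. The finite $p$-subgroups of $G$ form finitely many conjugacy classes.

Let $\Lambda_G$ be the ring spectrum $\Sp[[G]]$, and write $\Hom_G$ for the mapping spectrum of left $\Lambda_G$-modules. We pass between left and right modules by inversion in $G$. A module is \emph{coherent} if it is perfect over $\Lambda_U$. Equivalently, it is bounded below and its total integral homology is finitely generated over $\Z_p[[G]]$. The functor
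\[ M^*=\Hom_G(M,\Lambda_G)\simeq\Hom_U(M,\Lambda_U)\]
is a duality on coherent modules. The trivial module $\Sp$ is coherent, and we put $\omega_G=\Sp^*$. By Poincar\'e duality, $\omega_G$ is a $p$-complete sphere of dimension $-d$. The group acts on its homology by a character $\epsilon$, which up to inversion is the determinant of the adjoint representation.

For a finite subgroup $F$ we have $\Sp[[G/F]]\simeq\Lambda_G\otimes_{\Sp[F]}\Sp$, and the norm map identifies this module with its dual. Let $\cC_G$ be the thick subcategory generated by the $\Sp[[G/F]]$ for finite $p$-subgroups $F$. It is closed under duality. By the transfer, it contains $\Sp[[G/F]]$ for every finite $F$.

For coherent $M$ and an open normal subgroup $U'\le U$, the module $M_{U'}=\Sp[G/U']\otimes_{\Lambda_G}M$ is a finite $\Sp$-module, and $M\simeq\lim M_{U'}$. We give
\[M\hot M'=\lim_{U'} M_{U'}\otimes M'_{U'}\]
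the diagonal action. If $M'$ is a sphere, its underlying spectrum is $M\otimes M'$. In that case shearing at each finite level gives an equivalence, natural in the orbit,
\begin{equation}\label{eq:shear}
\Sp[[G/F]]\hot M'\simeq\Lambda_G\otimes_{\Sp[F]}M'.
\end{equation}

For $w\in G$ of finite order prime to $p$, let $\chi_M(w)$ be the alternating trace of $w$ on the rational homology of $M_U$. It is additive in $M$, and $\chi_{M^*}(w)=\chi_M(w^{-1})$. Finitely generated projective modules are determined by $\chi$, by Brauer theory for $G/U$.

The next lemma uses Serre's tensor induction argument \cite{Serre71}, as does \cite{Sym}.

\begin{lemma}\label{lem:perfect}
Let $M$ be coherent, and suppose that $H_*(M_{hF};\F_p)$ is bounded for every finite $p$-subgroup $F$. Then $M$ is a perfect $\Lambda_G$-module.
\end{lemma}
\begin{proof}
By the transfer we may assume that $G$ is pro-$p$. Then $\pi_0\Lambda_G$ is local, and it suffices to show that $\F_p\otimes_{\Lambda_G}M$ is bounded. Its homotopy is dual to $H^*(G;I)$, where $I$ is the bounded complex of discrete $G$-modules Pontryagin dual to $\F_p\otimes M$. By hypothesis, $H^j(F;I)=0$ for all finite $F$ and all $j$ above a fixed bound.

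Take a finite free resolution of $\F_p$ over $\F_p[[U]]$ and form its completed tensor induction to $G$. The result is a resolution of $\F_p$ of finite length by modules $\F_p[[Z]]$, where $Z$ is a profinite $G$-set on which $U$ acts freely. (The Koszul signs define characters of pro-$p$ groups with values in $\F_p^\times$, so they are trivial.) It is thus enough to bound the groups $H^j(G;C(Z,I))$. Such a group is the group of sections of a sheaf on the profinite space $G\backslash Z$, with stalks $H^j(G_z;I)$. The stabilizers $G_z$ are finite, so the stalks vanish above the fixed bound.
\end{proof}

\section{Geometric Fixed Points}\label{sec:fixed}

Here we use the Segal conjecture to recognize objects and construct maps in $\cC_G$.

For a spectrum $M$ with an action of a finite $p$-group $K$, let $\Phi^KM$ be the geometric fixed points of the associated cofree genuine $K$-spectrum. Explicitly,
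\begin{equation}\label{eq:phi}
\Phi^KM=\colim_j\,(S^{jV}\otimes M)^{hK},
\end{equation}
where $V$ is a real representation with $V^K=0$ and $V^{K'}\ne0$ for every proper subgroup $K'$. This functor is exact and lax symmetric monoidal, and $\Phi^1M=M$.

For a finite $p$-group $F$, call an $F$-spectrum \emph{tame} if it lies in the thick subcategory generated by the $\Sp[[Z]]$ for profinite $F$-sets $Z$.

\begin{lemma}\label{lem:segal}
Let $F$ be a finite $p$-group and $M$ an $F$-spectrum.
\begin{enumerate}
\item[(a)] The natural map $\Sp[[Z^K]]\to\Phi^K\Sp[[Z]]$ is an equivalence for every profinite $F$-set $Z$ and every $K\le F$.
\item[(b)] If $\Phi^KM$ is $c$-connective for all $K\le F$, then $M^{hF}$ is $c$-connective and $\pi_cM^{hF}\to\pi_c\Phi^FM$ is surjective.
\item[(c)] Suppose that $M$ is tame, that $K$ is normal in $F$, and that $\Phi^{K'}M=0$ whenever $K<K'\le F$. Then $H_*((\Phi^KM)_{h(F/K)};\F_p)$ is bounded.
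\end{enumerate}
\end{lemma}
\begin{proof}
By Carlsson's theorem \cite{Car}, the $p$-completed genuine suspension spectrum of a finite $F$-set is cofree. So the cofree spectrum on $\S[[Z]]$ is the limit of these for the sets $Z_i$. Smashing with a genuine spectrum of finite type commutes with limits of connective towers. Applying this to the universal space for the proper subgroups of $K$ gives (a). Part (b) is isotropy separation.

For (c), let $N$ be the genuine $F/K$-spectrum of geometric $K$-fixed points. It lies in the thick subcategory generated by limits as above. These limits have their Bredon homology with constant $\F_p$ coefficients in degree zero, so the Bredon homology of $N$ is bounded. By hypothesis $N$ is free, and its Bredon homology is therefore the homology of its homotopy orbits.
\end{proof}

From now on $K$ denotes a finite $p$-subgroup of $G$. Put $W_K=N_G(K)/K$ and $U_K=C_U(K)$. The group $U_K$ is open, normal and torsion-free in $W_K$. If $M$ is a $\Lambda_G$-module, then choosing $V$ in \eqref{eq:phi} to be a representation of $N_G(K)/U_K$ makes $\Phi^KM$ a $\Lambda_{W_K}$-module. The set $(G/F)^K$ consists of finitely many free $U_K$-orbits. Hence objects of $\cC_G$ satisfy the hypotheses of the next proposition.

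\begin{proposition}\label{prop:member}
Let $M$ be a $\Lambda_G$-module which is tame over every finite $p$-subgroup, and suppose that every $\Phi^KM$ is coherent.
\begin{enumerate}
\item[(a)] If $\Phi^{K'}M=0$ whenever $|K'|>|K|$, then $\Phi^KM$ is perfect over $\Lambda_{W_K}$.
\item[(b)] The module $M$ belongs to $\cC_G$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) follows from Lemmas \ref{lem:segal}(c) and \ref{lem:perfect}.

For (b), choose $K$ of maximal order with $\Phi^KM\neq0$. After replacing $M$ by $M\oplus\Sigma M$, the perfect module $\Phi^KM$ has class zero in $K_0$, so it is built from finitely many free cells. By \eqref{eq:phi}, any class in $\pi_j\Phi^KM$ is represented by a map
\[\Lambda_G\otimes_{\Sp[K]}S^{j-V}\to M\]
for some $V$ with $V^K=0$. The source lies in $\cC_G$. Its geometric fixed points are $\Sigma^j\Lambda_{W_K}$ at $K$, and they vanish at groups not subconjugate to $K$. By coning off finitely many such maps we kill $\Phi^KM$, changing $\Phi^{K'}M$ only for $K'$ subconjugate to $K$. After finitely many repetitions all the geometric fixed points vanish, including $\Phi^1M=M$.
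\end{proof}

Next we compute the geometric fixed points of duals and of mapping spectra. The spectrum $\Hom_U(M,N)$ has an action of $G/U$, with homotopy fixed points $\Hom_G(M,N)$.

\begin{lemma}\label{lem:hom}
Let $M,N\in\cC_G$.
\begin{enumerate}
\item[(a)] There is a natural equivalence $\Phi^K(M^*)\simeq(\Phi^KM)^*$ of $\Lambda_{W_K}$-modules.
\item[(b)] For a $p$-subgroup $\bar K\le G/U$, there is a natural equivalence
\[\Phi^{\bar K}\Hom_U(M,N)\simeq\prod_K\Hom_{U_K}(\Phi^KM,\Phi^KN).\]
The product is over the $U$-conjugacy classes of finite subgroups with image $\bar K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply the lax monoidal functor $\Phi^K$ to the evaluation maps $M\otimes M^*\to\Lambda_U$ and $\Hom_U(M,N)\otimes M\to N$. In the first, $K$ acts on $\Lambda_U$ by conjugation, so $\Phi^K\Lambda_U=\Lambda_{U_K}$. We obtain natural maps from left to right in (a) and (b), and it suffices to check them on $M=\Sp[[Z]]$ and $N=\Sp[[Z']]$, where $Z$ and $Z'$ are orbits with finite stabilizers.

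The self-duality of $\Sp[[Z]]$ pairs $z$ and $z'$ to the element of $U$ carrying $z'$ to $z$, and to zero if there is none. On $Z^K$ this restricts to the same pairing for $U_K$, which proves (a). For (b), we have $\Hom_U(M,N)=\Sp[[(Z\times Z')/U]]$, and the $\bar K$-fixed points of $(Z\times Z')/U$ are $\coprod_K(Z^K\times Z'^K)/U_K$.
\end{proof}

\begin{cor}\label{cor:omega}
The modules $\Sp$ and $\omega_G$ lie in $\cC_G$, and $\Phi^K\omega_G\simeq\omega_{W_K}$. The restriction of $\omega_G$ to a finite subgroup $F$ lies in $\cC_F$.
\end{cor}
\begin{proof}
Since $\Phi^K\Sp=\Sp$, Proposition \ref{prop:member} applies to $\Sp$. Now dualize and use Lemma \ref{lem:hom}(a). For the last claim, apply Proposition \ref{prop:member} to the group $F$.
\end{proof}

The following result will let us alter a map at one subgroup without disturbing the larger ones.

\begin{proposition}\label{prop:realize}
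Let $M,N\in\cC_G$, and suppose that $\Hom_{U_K}(\Phi^KM,\Phi^KN)$ is connective for every $K$.
\begin{enumerate}
\item[(a)] The spectrum $\Hom_G(M,N)$ is connective.
\item[(b)] Let $\vartheta:\Phi^KM\to\Phi^KN$ be a $\Lambda_{W_K}$-module map factoring through a shift of a finitely generated projective module. Then $\vartheta=\Phi^K\theta$ for some $\theta:M\to N$ such that $\Phi^{K'}\theta=0$ whenever $|K'|\ge|K|$ and $K'$ is not conjugate to $K$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:hom}(b) and \ref{lem:segal}(b), the homotopy fixed points of $\Hom_U(M,N)$ under any $p$-subgroup of $G/U$ are connective. A transfer from a Sylow subgroup gives (a).

The identity of $\Lambda_{W_K}$ is a transfer from $U_K$, so $\vartheta$ is the transfer of a $\Lambda_{U_K}$-module map $\vartheta_0$. The same two lemmas, applied to the image of $K$ in $G/U$, provide a $\Lambda_{KU}$-module map $\theta_0:M\to N$ with $\Phi^K\theta_0=\vartheta_0$ and with $\Phi^{K''}\theta_0=0$ for the other conjugacy classes of complements $K''$ to $U$ in $KU$. Let $\theta$ be the transfer of $\theta_0$ to $G$.

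By the double coset formula, $\Phi^{K'}\theta$ is a sum of transfers of the maps $\Phi^{K''}\theta_0$. The sum runs over the $KU$-conjugacy classes of subgroups $K''\le KU$ which are $G$-conjugate to $K'$. If $|K'|\geq|K|$, each such $K''$ is a complement to $U$, so only $K''=K$ can contribute. The Weyl group of $K$ in $KU$ is $U_K$, so this contribution is $\vartheta$.
\end{proof}

\section{Descent and Finite Resolutions}\label{sec:resolutions}

We now pass to the $K(n)$-local category and prove the resolution theorem. Write $E=E_n$, and let $\wedge$ denote the $K(n)$-local smash product. Colimits of $K(n)$-local spectra are formed $K(n)$-locally. Recall that the norm $N_{hF}\to N^{hF}$ is then an equivalence for every finite group $F$ \cite{GS,HSad}.

Let $H_0\le H\le\G_n$ be closed subgroups with $H_0$ normal in $H$. Put $G=H/H_0$ and $A=E^{hH_0}$. By \cite{DH}, $A$ is the colimit of the spectra $E^{hH_0U_i}$, where $U_i$ runs through the open normal subgroups of $\G_n$. Moreover $\pi_*(E\wedge A)$ is the module $C(\G_n/H_0,E_*)$ of continuous functions. The group $G$ acts on each $E^{hH_0U_i}$ through a finite quotient, so $A$ is a $\Lambda_G$-module.

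\begin{lemma}\label{lem:descent}
For $M\in\cC_G$ and any $K(n)$-local $\Lambda_G$-module $N$, the natural map
\[L_{K(n)}(M^*\otimes_{\Lambda_G}N)\to\Hom_G(M,N)\]
is an equivalence. Furthermore, $\Hom_G(\Sp,A)\simeq E^{hH}$.
\end{lemma}
\begin{proof}
For $M=\Sp[[G/F]]$ the map is the norm, and the first claim follows. In particular $\Hom_G(\Sp,-)$ commutes with $E\wedge-$, by Corollary \ref{cor:omega}. The groups
\[\Ext^*_{\Z_p[[G]]}\bigl(\Z_p,C(\G_n/H_0,E_*)\bigr)\]
reduce to $C(\G_n/H,E_*)$ in degree zero. So the natural map $E^{hH}\to\Hom_G(\Sp,A)$ is an equivalence after applying the conservative functor $E\wedge-$.
\end{proof}

\begin{thm}\label{thm:resolution}
Let $H\le\G_n$ be a closed subgroup of dimension $d$. There is a tower $E^{hH}=\mathcal X_d\to\cdots\to\mathcal X_0\to0$ with fibers $\Sigma^{-i}\mathcal Z_i$, where each $\mathcal Z_i$ is a retract of a finite product of spectra $E^{hF}$ for finite $p$-subgroups $F\le H$. The sequence $E^{hH}\to\mathcal Z_0\to\cdots\to\mathcal Z_d$ induces a resolution on Morava modules.
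\end{thm}
\begin{proof}
Take $G=H$. By Lemma \ref{lem:segal}, the mapping spectra
\[\Hom_G(\Sp[[G/F]],\Sp[[G/F']])=\Sp[[G/F']]^{hF}\]
are connective. By \cite[Theorem 4.3.2 and Proposition 5.2.2]{Bon}, $\cC_G$ therefore has a bounded weight structure, whose heart consists of the retracts of finite sums of the $\Sp[[G/F]]$. An object $M$ has weights $\geq a$ exactly when all the $M^{hF}$ are $a$-connective. Duality preserves the heart, so it reverses weights.

We have $\Phi^K\Sp=\Sp$, while $\Phi^K\omega_G$ is a sphere of dimension $-\dim W_K\geq-d$. By Lemma \ref{lem:segal}(b), $\Sp$ has weights $\geq0$ and $\Sp^*$ has weights $\geq-d$. So $\Sp$ has weights in $[0,d]$. This means that it has a filtration with quotients $P_0,\Sigma P_1,\dots,\Sigma^dP_d$, where each $P_i$ lies in the heart. Applying $\Hom_G(-,E)$ gives the tower, with $\mathcal Z_i=\Hom_G(P_i,E)$.

Each $P_i$ has its integral homology in degree zero, so
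\[0\to\pi_0P_d\to\cdots\to\pi_0P_0\to\Z_p\to0\]
is exact. The Morava modules are obtained by mapping this sequence into $C(\G_n,E_*)$. By Shapiro's lemma the higher $\Ext$ groups of all its terms vanish, so the resulting sequence is exact too.
\end{proof}

\section{Isogenies and the Tree}\label{sec:tree}

For the rest of the paper $n=2$, and $p$ and $\ell$ are as in the main theorem. We first describe $Q(\ell)$ in terms of a graph.

Choose a supersingular elliptic curve over $\F_p$ whose Frobenius has square $-p$. Its endomorphisms are defined over $\F_{p^2}$. They form a maximal order $\cO$ in the quaternion algebra $B$ over $\Q$ ramified at $p$ and $\infty$. Let $E$ be the Lubin--Tate spectrum of its formal group over $\F_{p^2}$, and put $\Gal=\Gal(\F_{p^2}/\F_p)$. Then
\[\G_2=\cO_p^\times\rtimes\Gal=B_p^\times/\langle-p\rangle.\]
The main theorem of \cite{Beh07} is an equivalence of ring spectra
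\begin{equation}\label{eq:behrens}
Q(\ell)\simeq E^{h(\cO[1/\ell]^\times\rtimes\Gal)},
\end{equation}
where the group is discrete. (It is stated there over $\overline{\F}_p$. Taking fixed points for $\Gal(\overline\F_p/\F_{p^2})$ gives the form above.)

Let $\bG$ be the algebraic group $B^\times/\G_m$, so that $\bG(\Q_p)=\G_2/\Z_p^\times$. The reduced norm gives a surjection $\nu:\bG(\Q_p)\to\Q_p^\times/(\Q_p^\times)^2$. Put
\[\Gamma=\cO[1/p\ell]^\times/\Z[1/p\ell]^\times,\qquad G=\nu^{-1}\langle p,\ell\rangle.\]
The group $G$ has dimension $3$. It equals $\bG(\Q_p)$ when $p$ is odd, and has index two when $p=2$. We choose $U\le G$ to be normal in $\bG(\Q_p)$.

We use two standard consequences of strong approximation \cite{Voi}. The group $\Gamma$ is dense in $G$ (see also \cite{BL}). The group $\bG(\Q)$ acts transitively on the set $\cV$ of maximal $\Z[1/p\ell]$-orders of $B$, and $\Gamma$ is the stabilizer of $\cO[1/p\ell]$.

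Let $A=E^{h\Z_p^\times}$, and let $R$ be the homotopy fixed points of $E$ under the preimage of $G$ in $\G_2$. Thus $R=S_{K(2)}$ for odd $p$. For $p=2$, $R$ is the quadratic extension called $\tilde S$ in the introduction.

The kernel of $\cO[1/\ell]^\times\rtimes\Gal\to\Gamma$ is $\pm\ell^\Z$. By our choice of $\ell$, the inclusion $\pm\ell^\Z\to\Z_p^\times$ induces an isomorphism on cohomology with coefficients in finite $p$-groups. Hence $A\simeq E^{h(\pm\ell^\Z)}$, and \eqref{eq:behrens} becomes
\begin{equation}\label{eq:QA}
Q(\ell)\simeq A^{h\Gamma}.
\end{equation}

Let $\cT$ be the barycentric subdivision of the Bruhat--Tits tree of $\bG(\Q_\ell)=PGL_2(\Q_\ell)$. The group $\Gamma$ acts on it with finite stabilizers and finite quotient. Define profinite graphs
\[ Y=G\times_\Gamma\cT,\qquad \tilde Y=\bG(\Q_p)\times_\Gamma\cT=\bG(\Q_p)\times_{\bG(\Q)}(\cT\times\cV).\]
If $p$ is odd, then $\tilde Y=Y$, and we put $Y'=Y$ and $\Gamma'=\Gamma$. If $p=2$, then $\tilde Y=Y\sqcup Y'$, and every element $g\notin G$ exchanges the two parts. In that case $Y'=G\times_{\Gamma'}\cT$ for a conjugate $\Gamma'=g\Gamma g^{-1}$.

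Attaching the cells of $Y$ gives a module
\[\Sp[[Y]]\simeq\Lambda_G\otimes_{\Sp[\Gamma]}\Sp\]
in $\cC_G$, with $\Phi^K\Sp[[Y]]=\Sp[[Y^K]]$, and likewise for $Y'$. We call a profinite graph $Z$ \emph{acyclic} if $\Sp[[Z]]\to\Sp$ is an equivalence. We abbreviate $\chi_{\Sp[[Z]]}$ to $\chi_Z$. Thus $\chi_{Y^K}(w)$ is the Lefschetz number of $w$ on the finite graph $Y^K/U_K$.

\section{Fixed Points Made Explicit}\label{sec:explicit}

This section contains the arithmetic. Below, $\epsilon$ is the character by which $W_K$ acts on the homology of $\omega_{W_K}$.

\begin{proposition}\label{prop:arith}
Every finite $p$-subgroup $K\le G$ satisfies one of the following.
\begin{enumerate}
\item[(I)] One of $Y^K$ and $Y'^K$ is acyclic and the other is empty.
\item[(II)] We have $\dim W_K=2c+1$ with $c\in\{0,1\}$. For $Z=Y^K$ and $Z=Y'^K$, the $\Lambda_{U_K}$-module $\Sp[[Z]]$ is built from finitely many free cells of dimensions in $[0,c]$, and the cofiber of $\Sp[[Z]]\to\Sp$ is $(c+1)$-connective. For $w\in W_K$ of finite order prime to $p$,
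\begin{equation}\label{eq:euler}
\chi_{Y^K}(w)-\epsilon(w)\chi_{Y'^K}(w)=1-\epsilon(w).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The trivial group.} Here $c=1$ and $\epsilon=1$, and the graphs are connected because $\Gamma$ is dense. Equation \eqref{eq:euler} is clear for odd $p$. If $p=2$, then $w$ has order $1$ or $3$, so it centralizes an unramified quadratic field in $B_2$. That field contains an element $g$ of norm $-1$, and $-1\notin\langle2,\ell\rangle$. So $g$ gives a $w$-equivariant isomorphism $Y/U\cong Y'/U$. Thus (II) holds.

\smallskip
\emph{The other groups.} An element of order $m>1$ in $\bG(\Q_p)$ lifts to some $x$ for which $x/\bar x$ is a primitive $m$-th root of unity in the quadratic field $\Q_p(x)$. Finite $p$-subgroups of $PGL_2$ in characteristic zero are cyclic or dihedral. So a nontrivial $K$ is $C_3$ with $p=3$, or else $p=2$ and $K$ is $C_2$, $C_4$, $C_2\times C_2$, or dihedral of order $8$.

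The second description of $\tilde Y$ gives
\begin{equation}\label{eq:fix}
\tilde Y^K=\coprod_\rho C_\rho(\Q_p)\times_{C_\rho(\Q)}(\cT^\rho\times\cV^\rho).
\end{equation}
Here $\rho$ runs through the conjugacy classes of homomorphisms $K\to\bG(\Q)$ which become conjugate to the inclusion over $\Q_p$, and $C_\rho$ is the centralizer of $\rho$. Each $\cT^\rho$ is a nonempty tree. The set $\cV^\rho$ is empty unless all reduced norms of elements of $\rho(K)$ lie in $\langle p,\ell\rangle\subset\Q^\times/(\Q^\times)^2$. This group of order four injects into $\Q_p^\times/(\Q_p^\times)^2$.

\smallskip
\emph{Noncyclic groups.} Suppose $p=2$ and $K=C_2\times C_2$. Its generators lift to anticommuting elements with squares $-a$ and $-b$, for uniquely determined positive divisors $a,b$ of $2\ell$. By the Skolem--Noether theorem, at most one $\rho$ contributes to \eqref{eq:fix}.

The rational quaternion algebra $(-a,-b)$ is ramified at $\infty$ and at $2$, and is unramified away from $2\ell\infty$. By Hilbert reciprocity it is unramified at $\ell$. So it is $B$, and $\rho$ exists. The two lifts generate a maximal $\Z[1/2\ell]$-order, which is then the only point of $\cV^\rho$. Since $C_\rho=\rho(K)$, we find that $\tilde Y^K=\cT^\rho$ is a tree.

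For dihedral $K$ of order $8$, the graph $\tilde Y^K$ is the fixed set of an involution of such a tree, so it is again a tree. In both cases (I) holds.

\smallskip
\emph{Cyclic groups.} The generator lifts to an element $x$ which we may take to be $\zeta_3$ if $K=C_3$, to be $1+i$ if $K=C_4$, and to be $\sqrt{-a}$ with $a\mid2\ell$ if $K=C_2$. The corresponding imaginary quadratic field $L$ is not split at $p$, so it embeds in $B$. By Skolem--Noether, exactly one $\rho$ contributes.

Let $T$ be the torus $L^\times/\G_m$. Then $C_\rho=T$, except that for $K=C_2$ the torus has index two in $C_\rho$, both over $\Q$ and over $\Q_p$. So $\dim W_K=1$, and we may replace $C_\rho$ by $T$ in \eqref{eq:fix}.

The set $\cV^\rho$ consists of the maximal orders containing $\cO_L[1/p\ell]$. It is a torsor under the group of fractional ideals of this ring modulo the rational ones. Therefore $\tilde Y^K$ is a nonempty finite disjoint union of graphs
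\[T(\Q_p)\times_{\Delta}\cT^\rho,\qquad \Delta=\cO_L[1/p\ell]^\times/\Z[1/p\ell]^\times,\]
and there is only one of them if $L$ has class number one. If $\ell$ does not split in $L$, then $\Delta$ is finite. In that case the components are trees, and $\Sp[[\tilde Y^K]]$ is a finite free $\Lambda_{U_K}$-module. There are three cases.

(i) Let $p=3$. Since $\ell\equiv2\pmod 3$, it is inert in $L=\Q(\zeta_3)$. We have $\Delta=C_6$ and $T(\Q_3)\cong C_6\times\Z_3$. So the components of $Y^K/U_K$ are trees and form a torsor under a finite cyclic $3$-group. If $\epsilon(w)=-1$, then $w$ inverts $T$ and hence fixes exactly one component. Thus $\chi_{Y^K}(w)=1$. If $\epsilon(w)=1$, then \eqref{eq:euler} is trivial because $Y'=Y$. So (II) holds with $c=0$.

For $p=2$, the prime $\ell$ splits in exactly one of the four fields $\Q(\sqrt{-a})$. Call it $L^0$. It is $\Q(i)$ if $\ell\equiv5$, and $\Q(\sqrt{-2})$ if $\ell\equiv3\pmod 8$. Both $2$ and $\ell$ are norms from $L^0$, so the index two subgroup $\langle2,\ell\rangle$ is the local norm group of $L^0$ at $2$.

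(ii) Let $p=2$ and $L\ne L^0$. The four fields have distinct completions at $2$, and hence distinct local norm groups. So there is $g\in T(\Q_2)$ outside $G$. It exchanges $Y^K$ and $Y'^K$, so both are nonempty. An element of odd order in $W_K$ lifts to $T(\Q_2)$. It therefore commutes with $g$ and has $\epsilon=1$, which gives \eqref{eq:euler}. So (II) holds with $c=0$.

(iii) Let $p=2$ and $L=L^0$, a field of class number one. Let $\mu$ be the cyclic group generated by $1+i$, respectively $\sqrt{-2}$. It is the torsion subgroup of $T(\Q_2)$, and
\[T(\Q_2)\cong\mu\times\Z_2,\qquad\Delta=\mu\times\lambda^\Z,\]
where $\lambda$ has norm $\ell$. Since $\nu(\mu)=\langle2\rangle$ does not contain $\ell$, the image of $\lambda$ is not a square in $T(\Q_2)/\mu$. So it is a topological generator. The homology of $\tilde Y^K$ is $H_*(\Delta;\Z_2[[T(\Q_2)]])$, which is therefore $\Z_2$ in degree zero. Thus $\tilde Y^K$ is acyclic, and (I) holds.
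\end{proof}

\section{Duality for the Graph}\label{sec:graph}

We now prove a universal form of the main theorem, in $\cC_G$. The first step is a cancellation lemma, valid for any compact $p$-adic Lie group $W$.

\begin{lemma}\label{lem:cancel}
Let $f:X\to J$ and $j:N\to J$ be maps of coherent $\Lambda_W$-modules. Let $C$ be the cofiber of $f$, and let $e$ be an integer. Suppose that
\begin{enumerate}
\item[(a)] $C$ is perfect and $\chi_C=0$;
\item[(b)] $X^*$ and $J^*$ are $(-e)$-connective;
\item[(c)] $C$ is $e$-connective, and $\pi_eN\to\pi_eC$ is surjective.
\end{enumerate}
Then there is a map $\vartheta:X\to N$, factoring through a shift of a finitely generated projective module, such that $f+j\vartheta$ is an equivalence.
\end{lemma}
\begin{proof}
By (b) and (c), the perfect module $C$ has Tor-amplitude in $[e,e+1]$. So it is the cofiber of a map $\Sigma^eP_1\to\Sigma^eP_0$ of shifted finitely generated projectives. Let $k$ be the quotient of $\Z_p[[W]]$ by its radical. We may take this map to be zero after tensoring with $k$. By (a) there is an isomorphism $\phi:P_1\to P_0$.

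By (c), the map $\Sigma^eP_0\to C$ lifts to $v:\Sigma^eP_0\to N$. The projection $\Sigma^{-1}C\to\Sigma^eP_1$ extends to a map $u:X\to\Sigma^eP_1$, because the obstruction lies in $[\Sigma^{-1}J,\Sigma^eP_1]$ and this group vanishes by (b). Put $\vartheta=v\phi u$.

Consider the effect on $\Tor_i(-)=\pi_i(k\otimes_{\Lambda_W}-)$. In the sequence
\[k\otimes P_1\to\Tor_eX\xrightarrow{f}\Tor_eJ\to k\otimes P_0,\]
the first map is retracted by $u$ and the last has the section $jv$. So $f$ is an isomorphism on $\Tor_i$ for $i\neq e$, where $\vartheta$ is zero. In degree $e$ we have
\[\Tor_eX=\ker u\oplus(k\otimes P_1),\qquad\Tor_eJ=\operatorname{im}f\oplus(k\otimes P_0),\]
and $f+j\vartheta$ is the direct sum of $f|_{\ker u}$ and $\phi$. Both are isomorphisms, and Nakayama's lemma completes the proof.
\end{proof}

Write $\omega=\omega_G$. By \eqref{eq:shear}, we have
\[X:=\Sp[[Y']]\hot\omega\simeq\Lambda_G\otimes_{\Sp[\Gamma']}\omega.\]
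The augmentation of $Y'$ induces the action map $X\to\omega$.

\begin{thm}\label{thm:graph}
The action map and the dual of the augmentation of $Y$ form a cofiber sequence
\[\Lambda_G\otimes_{\Sp[\Gamma']}\omega\longrightarrow\omega\longrightarrow\Sp[[Y]]^*.\]
\end{thm}
\begin{proof}
By Corollary \ref{cor:omega}, the restriction of $\omega$ to a finite subgroup $F$ lies in $\cC_F$. This has two consequences. First, $X\in\cC_G$, by \eqref{eq:shear}. Second, the lax monoidal map
\begin{equation}\label{eq:thom}
\Sp[[Y'^K]]\otimes\omega_{W_K}\to\Phi^KX
\end{equation}
is an equivalence, as one checks with an orbit of $K$ in place of $\omega$.

Let $N=\Sigma^{-1}\Sp[[Y]]^*$, and let $J$ be the fiber of $\omega\to\Sp[[Y]]^*$, with its map $j:N\to J$. We must find an equivalence $f:X\to J$ over $\omega$.

Suppose that $K$ is of type (II) in Proposition \ref{prop:arith}, and put $e=-c-1$. The sphere $\omega_{W_K}$ has dimension $-2c-1$. From \eqref{eq:thom} and Lemma \ref{lem:hom}(a) we obtain the following.
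\begin{enumerate}
\item[(1)] Over $U_K$, the module $\Phi^KX$ has finitely many cells, all of dimension at most $e$. In particular $(\Phi^KX)^*$ is $(-e)$-connective.
\item[(2)] The cofiber of $\Phi^KX\to\omega_{W_K}$ is $(e+1)$-connective.
\item[(3)] The module $\Phi^KN=\Sigma^{-1}\Sp[[Y^K]]^*$ is $e$-connective.
\item[(4)] The module $(\Phi^KJ)^*$ is the cofiber of $\Sp[[Y^K]]\to\Sp$, so it is $(-e)$-connective.
\end{enumerate}
By (1) and (3), $\Hom_{U_K}(\Phi^KX,\Phi^KN)$ is connective. If $K$ is of type (I), this spectrum is zero, since its source or its target is. So Proposition \ref{prop:realize} applies to $X$ and $N$. In particular $[X,\Sigma N]=0$, and $X\to\omega$ lifts to a map $f:X\to J$. For every $\theta:X\to N$, the map $f+j\theta$ is another lift.

We now arrange that $\Phi^Kf$ is an equivalence, taking the conjugacy classes of $K$ in order of decreasing size. For $K$ of type (I) there is nothing to do. Indeed, either $\Phi^KX$ and $\Phi^KJ$ both vanish, or both map to $\omega_{W_K}$ by equivalences.

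Let $K$ be of type (II), and suppose that $f$ is an equivalence on the geometric fixed points of all larger groups. We check the hypotheses of Lemma \ref{lem:cancel} for $\Phi^Kf$ and $\Phi^Kj$. The cofiber $C$ of $\Phi^Kf$ is perfect by Proposition \ref{prop:member}(a). Hypothesis (b) is (1) and (4). Hypothesis (c) follows from (2), (3), and the cofiber sequence
\[\Phi^KN\to C\to\operatorname{cofib}(\Phi^KX\to\omega_{W_K}).\]

It remains to compute $\chi_C$. The group $U_K$ is either $\Z_p$ or a three-dimensional Poincar\'e duality group with finite abelianization. Its rational homology therefore lies in degrees $0$ and $2c+1$, and $\chi_{\Sp}=1-\epsilon$, where $\epsilon$ takes the values $\pm1$. Twisting by the odd sphere $\omega_{W_K}$ multiplies $\chi$ by $-\epsilon$. Since Lefschetz numbers are integers, dualizing does not change $\chi_{Y^K}$. Thus
\[\chi_C=\chi_{\omega_{W_K}}-\chi_{Y^K}-\chi_{\Phi^KX}=(1-\epsilon)-\chi_{Y^K}+\epsilon\chi_{Y'^K},\]
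which is zero by \eqref{eq:euler}.

Lemma \ref{lem:cancel} now provides a map $\vartheta$, and Proposition \ref{prop:realize}(b) lifts it to $\theta:X\to N$. Replacing $f$ by $f+j\theta$ makes $\Phi^Kf$ an equivalence, and does not affect the classes already treated. The last class is $K=1$, where $\Phi^1f=f$.
\end{proof}

\section{Duality for $Q(\ell)$}

It remains to carry Theorem \ref{thm:graph} into the $K(2)$-local category and to recognize its first term. Write $D_R=\Hom_R(-,R)$. By Lemma \ref{lem:descent}, we have a trace map
\[t:\omega\wedge A\to L_{K(2)}(\omega\otimes_{\Lambda_G}A)\simeq R.\]
It is $R$-linear, and invariant under the diagonal action of the discrete group underlying $G$. The following is a version of the calculation of $DE$ in \cite{Str,BGHS}. We prove it because we need this particular pairing.

\begin{lemma}\label{lem:trace}
Multiplication followed by $t$ induces an equivariant equivalence $\omega\wedge A\to D_RA$.
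\end{lemma}
\begin{proof}
The map is equivariant because $G$ acts on $A$ by $R$-algebra maps. Consider the map of left $\Lambda_G$-modules
\[m:\Lambda_G\wedge A\to\Hom_R(A,A),\qquad m(\lambda\otimes a)(b)=\lambda(ab).\]
The ring $A$ is a colimit of finite Galois extensions of $R$, with groups $G/U'$ \cite[Theorem 5.4.4]{Rog}. Hence $\Hom_R(A,A)\simeq\lim A[G/U']$, where $a[g]$ is the map $b\mapsto a\,g(b)$.

Smash with a finite complex $V$ of type $2$. The groups $\pi_i(A\wedge V)$ are finite, so both the source and the target of $m$ then have homotopy groups $\Z_p[[G]]\otimes\pi_i(A\wedge V)$. On these, $m$ is the shearing isomorphism $g\otimes a\mapsto g(a)[g]$. So $m$ is an equivalence. By Lemma \ref{lem:descent}, applying $\Hom_G(\Sp,-)$ to $m$ gives the map in the statement.
\end{proof}

\begin{thm}\label{MainThm}
If $p$ is odd and $\ell$ generates $\Z_p^\times$ topologically, there is a cofiber sequence
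\[ DQ(\ell)\xrightarrow{D\eta}S_{K(2)}\xrightarrow{\eta}Q(\ell).\]
If $p=2$ and $\ell\equiv\pm3\pmod 8$, there is a cofiber sequence
\[ DQ(\ell)\xrightarrow{\sigma\circ D\eta}\tilde S\xrightarrow{\eta}Q(\ell).\]
\end{thm}
\begin{proof}
Apply $L_{K(2)}(-\otimes_{\Lambda_G}A)$ to Theorem \ref{thm:graph}. By Lemma \ref{lem:descent} and \eqref{eq:QA}, we obtain a cofiber sequence
\[(\omega\wedge A)_{h\Gamma'}\xrightarrow{t}R\xrightarrow{\eta}A^{h\Gamma}\simeq Q(\ell).\]
Lemma \ref{lem:trace} identifies the first map with the map $(D_RA)_{h\Gamma'}\to R$ given by evaluation at $1$. This factors as
\[(D_RA)_{h\Gamma'}\to D_R(A^{h\Gamma'})\to R,\]
where the second map is dual to the unit.

We claim that the first of these two maps is an equivalence. The action of $\Gamma'$ on the tree reduces the claim to the finite stabilizers $F$. By $K(2)$-local Tate vanishing, both $(D_RM)_{hF}$ and $D_R(M^{hF})$ take colimits of $R$-modules $M$ with $F$-action to limits. They agree on induced modules, so they agree in general.

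For odd $p$ we have $\Gamma'=\Gamma$ and $R=S_{K(2)}$, and the proof is complete. For $p=2$, the trace form of the Galois extension $S_{K(2)}\to R$ identifies $D_R$ with $D$. The element $g$ with $\Gamma'=g\Gamma g^{-1}$ gives an equivalence $A^{h\Gamma}\simeq A^{h\Gamma'}$ lying over the involution $\sigma$ of $R$. Under it, the dual of the unit of $A^{h\Gamma'}$ becomes $\sigma\circ D\eta$.
\end{proof}

Thus $S_{K(2)}$ at odd primes, and $\tilde S$ at the prime $2$, is assembled from the three spectra \eqref{eq:Q} and their duals. Gross--Hopkins duality describes the part of the homotopy that $Q(\ell)$ misses. Let $M_2$ be the monochromatic layer, and let $I_2$ be the Brown--Comenetz dual of $M_2S^0$.

\begin{cor}
With $R=S_{K(2)}$ for odd $p$ and $R=\tilde S$ for $p=2$, there is a long exact sequence
\[\cdots\to\Hom\bigl(\pi_{-i}M_2(I_2\wedge Q(\ell)),\Q/\Z\bigr)\to\pi_iR\to\pi_iQ(\ell)\to\cdots.\]
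\end{cor}
\begin{proof}
The spectrum $I_2$ is $K(2)$-locally invertible \cite[Theorem 10.2]{HStr}. Hence $DQ(\ell)\simeq F(I_2\wedge Q(\ell),I_2)$, which is the Brown--Comenetz dual of $M_2(I_2\wedge Q(\ell))$.
\end{proof}

\end{document}
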